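\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}

\newcommand{\res}{{\upharpoonright}}
\newcommand{\Can}{\mathbf{C}}
\newcommand{\dia}{\diamondsuit}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\dom}{dom}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\begin{document}

\title{Homogeneous compacta without convergent sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that {\sf GCH} is consistent with the existence of an infinite,
separable, homogeneous compact space without nontrivial convergent sequences.
This gives a consistent negative answer to a question of Walter Rudin.
Under $\dia^+$ there is no separable example.
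\end{abstract}
\maketitle

\section*{Introduction}

In 1958 Walter Rudin \cite{Ru58} raised a question which in present
terminology reads as follows.
\begin{quotation}
Does every infinite homogeneous compact Hausdorff space contain a nontrivial
convergent sequence?
\end{quotation}
(A space is homogeneous if its autohomeomorphisms act transitively on it.)

Work on this question has proceeded from two sides; see \cite{AvM} for a
survey. Compact spaces that lack convergent sequences for a structural reason
have turned out not to be homogeneous. This was shown for
$\beta\omega\setminus\omega$ by Rudin \cite{Ru56} under {\sf CH} and by
Frol\'{\i}k \cite{Fr} in {\sf ZFC}, for infinite compact F-spaces by Kunen
\cite{Ku90}, and for infinite compact subspaces of finite powers of extremally
disconnected spaces by Reznichenko \cite{Re}. Infinite compact spaces that are
homogeneous for a structural reason have turned out to contain convergent
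sequences. Compact groups are dyadic \cite{Iv,Kz}, and so are the compact spaces
on which an $\omega$-narrow group acts continuously and transitively \cite{Us}.
In addition, homogeneous compact spaces of countable tightness are first
countable if $2^{\aleph_0}<2^{\aleph_1}$ \cite{dV}, and the homogeneity of a
particular compact space can depend on set theory \cite{vM}. As far as we know,
no counterexample to Rudin's question has been found under any hypothesis.

Our approach comes from another subject. Scharfenberger-Fabian \cite{SF} used
$\dia^+$ to build a Souslin algebra whose maximal chains are all isomorphic.
This calls for $2^{\aleph_1}$ isomorphisms, too many to be listed in a recursion
of length $\omega_1$. His idea is to build each of them only on a club set of
levels of a Souslin tree. Between two such levels, Kurepa's isomorphism lemma
extends the map freely. At a limit level only countably many maps are in play,
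and the new level is chosen so that all of them extend to it while a given
antichain is sealed.

An infinite compact space without convergent sequences has at least
$2^{\aleph_1}$ points, so making it homogeneous poses the same difficulty. We
keep the scheme of \cite{SF}. The levels become Cantor sets, a lifting lemma
for trivial bundles takes the place of Kurepa's lemma, and convergent sequences
take the place of antichains. One thing has to change. A level that seals a
sequence splits points, and a homeomorphism which is to move $x$ to $y$ must be
prepared for whichever halves $x$ and $y$ will choose. We therefore add the
homeomorphisms by forcing, and we make one limit level suitable for a whole
perfect set of possible homeomorphisms.

The outcome is a model of {\sf GCH} in which Rudin's question has a negative
answer, witnessed by a separable zero-dimensional space of weight $\aleph_1$.
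We also prove that $\dia^+$ excludes every example of this weight. Hence, for
separable spaces, the question is independent of {\sf ZFC}+{\sf GCH}. We do not
decide whether {\sf ZFC} alone yields a nonseparable example.

Several further ideas are borrowed. Destroying convergent sequences along an
inverse system of length $\omega_1$ goes back to Fedorchuk \cite{Fe}. Trees of
conditions that anticipate undecided information at a limit level are due to
Shelah \cite{Sh77}, and the argument from $\dia^+$ is modelled on his solution of
the Whitehead problem in $L$ \cite{Sh74}. Finding a countably closed dense set
in an iteration whose iterands are not countably closed is a device of Kunen
\cite{Ku78}.

Section \ref{sec:prelim} fixes notation. Sections
\ref{sec:towers}--\ref{sec:iteration} provide the tools: a way of adding limit
levels, two lifting lemmas, and the forcing. The main results are stated in
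Section \ref{sec:main}, where the shorter one is also proved. Section
\ref{sec:final} contains the combinatorial core of the longer proof, which is
completed in Section \ref{sec:proof}. Remarks and questions are collected in
Section \ref{sec:features}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Compact spaces}
A \emph{compactum} is a compact Hausdorff space. A convergent sequence is
\emph{nontrivial} if its terms are pairwise distinct. Let $f:Y\to X$ be a
continuous surjection. It is \emph{irreducible} if every nonempty open subset
of $Y$ contains $f^{-1}(O)$ for some nonempty open $O\subseteq X$. A
homeomorphism $h'$ of $Y$ \emph{lifts} a homeomorphism $h$ of $X$ if
$f\circ h'=h\circ f$.

In an inverse system $(K_\alpha)$ we write $x\res\alpha$ for the image in
$K_\alpha$ of a point $x$ of a later space or of the limit. A function on
$K_\alpha$ is also regarded as a function on all later spaces. For a limit
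ordinal $\gamma$ we put $K_{<\gamma}=\varprojlim_{\alpha<\gamma}K_\alpha$.

\subsection{Bundles}
Let $\Can$ be the Cantor set. A map $f:Y\to X$ between nonempty
zero-dimensional metrizable compacta is a \emph{bundle} if some homeomorphism
$Y\cong X\times\Can$ turns $f$ into the projection. A clopen set $U\subseteq Y$
is then called \emph{full} if $f(U)=X$.

\begin{lm}\label{lm:bundles}
\begin{enumerate}[a)]
\item A composition of bundles is a bundle. If the maps in
$X_0\leftarrow X_1\leftarrow\cdots$ are bundles, then so is
$\varprojlim X_n\to X_0$.
\item The restriction of a bundle to a full clopen set is a bundle.
\item Let $f:Y\to X$ be onto, and let $Y$ be a finite disjoint union of clopen
sets, on each of which $f$ is a bundle over a clopen subset of $X$. Then $f$ is
a bundle.
\end{enumerate}
\end{lm}

\begin{proof}
For a), successive trivializations identify $X_n$ with $X_0\times\Can^n$ and
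the limit with $X_0\times\Can^\omega$. For b), partition $X$ into finitely many
clopen sets $X'$ over each of which the given set has the form $X'\times C'$,
with $C'\subseteq\Can$ nonempty and clopen. Then $C'\cong\Can$. For c), consider
an atom $X'$ of the finite algebra generated by the images of the pieces. Over
$X'$, the space $Y$ is a nonempty finite disjoint union of copies of
$X'\times\Can$.
\end{proof}

\subsection{Forcing and diamonds}
General background is in \cite{Ku80}. Conditions in a countable support
iteration $(P_\xi)$ are functions with countable domains, so that
$P_\eta\subseteq P_\xi$ for $\eta<\xi$. We write $q\le p$ if $q$ is stronger
than $p$; this includes $\dom q\supseteq\dom p$. We use the standard fact that,
for limit $\xi$, a condition $p\in P_\xi$ belongs to a generic filter as soon
as $p\res\eta$ does for all $\eta<\xi$.

For stationary $S\subseteq\omega_1$ we use $\dia(S)$ in the following form:
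there is a sequence $(D_\alpha)_{\alpha\in S}$ such that every function
$F:\omega_1\to H(\omega_1)$ satisfies $F\res\alpha=D_\alpha$ for stationarily
many $\alpha\in S$. This implies {\sf CH}. The principle $\dia^+$ holds in $L$
and implies $\dia(S)$ for every stationary $S$; see \cite{De}.

\section{Towers and markers}\label{sec:towers}

\begin{defi}
A \emph{tower} of length $\lambda\le\omega_1$ is an inverse system
$(K_\alpha)_{\alpha<\lambda}$ such that
\begin{enumerate}[(i)]
\item $K_0$ is a single point;
\item $K_\beta\to K_\alpha$ is a bundle whenever $\alpha<\beta<\lambda$;
\item $K_\gamma\to K_{<\gamma}$ is irreducible for every limit $\gamma<\lambda$.
\end{enumerate}
The spaces $K_\alpha$ are its \emph{levels}. A tower of length $\delta+1$ is
said to have \emph{height} $\delta$.
\end{defi}

By Lemma \ref{lm:bundles}, a tower of countable length can always be continued.
We may take $K_{\delta+1}=K_\delta\times\Can$ at successors, and the
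\emph{trivial level} $K_\gamma=K_{<\gamma}$ at limits.

\begin{lm}\label{lm:separable}
The limit of a tower of length $\omega_1$ is an infinite, separable,
zero-dimensional compactum of weight at most $\aleph_1$.
\end{lm}

\begin{proof}
Only separability needs an argument. Call a sequence $(d_k)$ \emph{dense} if it
enters every nonempty open set infinitely often. We lift a dense sequence from
$K_0$ through all levels.

At a successor, let $(O_j)$ list a base of nonempty open sets of
$K_{\alpha+1}$, each infinitely often. Bundles are open, so there are distinct
indices $k_j$ with $d_{k_j}$ in the image of $O_j$. Lift $d_{k_j}$ into $O_j$
and lift the other terms arbitrarily. At a limit $\gamma\le\omega_1$ the threads
constructed so far form a dense sequence in $K_{<\gamma}$. If $\gamma<\omega_1$,
then any lift of it to $K_\gamma$ is dense, by irreducibility.
\end{proof}

Nontrivial limit levels will be defined from the following objects.

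\begin{defi}
Let $Y\to X$ be a bundle and $A$ a nonempty finite set. An \emph{$A$-marker} is
a continuous map
$$t=(t^g)_{g\in A}:Y\to\{-1,0,1\}^A$$
such that the preimage of every element of $\{-1,0,1\}^A$ is full. Its
\emph{support} is $\{w\mid t(w)\ne0\}$. A finite family of $A$-markers is
\emph{separated} if the supports are pairwise disjoint and the complement of
their union is full.
\end{defi}

Clopen partitions of $\Can$ give separated families of every finite size.
Subfamilies of separated families are separated.

\begin{defi}\label{defi:marked}
Let $(K_\alpha)_{\alpha<\gamma}$ be a tower and let $\delta_0<\delta_1<\cdots$
be cofinal in $\gamma$. Let $A_0\subseteq A_1\subseteq\cdots$ be nonempty finite
sets, and let $t_n$ be an $A_n$-marker for $K_{\delta_n+1}\to K_{\delta_n}$. The
\emph{marked level} $K_\gamma$ is the space of all pairs $(w,a)$, where
$w\in K_{<\gamma}$ and $a=(a^g_n)_{n<\omega,\,g\in A_n}$ is a family of signs
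$\pm1$ satisfying
\begin{equation}\label{eq:rule}
a^g_n=\begin{cases}
t^g_n(w)&\text{if }t^g_n(w)\ne0,\\
a^g_{n+1}&\text{if }t^g_n(w)=0.
\end{cases}
\end{equation}
It has the product topology and maps to $K_{<\gamma}$ by $(w,a)\mapsto w$.
\end{defi}

Thus $a^g_n$ records the first nonzero term of
$t^g_n(w),t^g_{n+1}(w),\dots$. If there is no such term, then the sequence
$(a^g_j)_{j\ge n}$ is constant and either sign is allowed. This is how points
are split.

\begin{lm}\label{lm:marked}
A tower continued by a marked level is a tower.
\end{lm}

\begin{proof}
Put $L_n=K_{\delta_n}\times\{\pm1\}^{A_n}$. Rule \eqref{eq:rule} defines a
continuous map $L_{n+1}\to L_n$, and $K_\gamma=\varprojlim L_n$. Partition
$L_{n+1}$ into the sets
$$\{w\in K_{\delta_{n+1}}\mid t_n(w)=\tau\}\times\{c\}.$$
By Lemma \ref{lm:bundles}.b), each of them is a bundle over a set of the form
$K_{\delta_n}\times\{c'\}$. For $\tau=0$ we have $c'=c\res A_n$, so these sets
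cover $L_n$. Hence $L_{n+1}\to L_n$ is a bundle by Lemma \ref{lm:bundles}.c). It
follows that $K_\gamma$ is a bundle over $L_n$, over $K_{\delta_n}$, and so over
every $K_\alpha$ with $\alpha<\gamma$. By compactness it maps onto
$K_{<\gamma}$.

Every nonempty open subset of $K_\gamma$ contains the preimage of a set
$O\times\{c\}\subseteq L_n$ with $O$ nonempty and open. The set
$$\{w\in K_{<\gamma}\mid w\res\delta_n\in O\text{ and }t_n(w)=c\}$$
is open, and it is nonempty because $t_n$ is a marker. By \eqref{eq:rule}, every
point above it is mapped into $O\times\{c\}$. This proves irreducibility.
\end{proof}

\section{Two lifting lemmas}\label{sec:lifting}

The first lemma plays the role that Kurepa's lemma and its variations have in
\cite{SF}. Let $\pi$ be an injective partial map from $A$ to $A$, and let
$\varepsilon:\dom\pi\to\{\pm1\}$. A homeomorphism $h$ \emph{respects} an
$A$-marker $t$ \emph{via} $(\pi,\varepsilon)$ if
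$$t^{\pi(g)}\circ h=\varepsilon(g)\,t^g\qquad\text{for all }g\in\dom\pi.$$
This property passes from $h$ to its lifts.

\begin{lm}\label{lm:lift}
Let $f:Y\to X$ be a bundle, $h$ a homeomorphism of $X$, and $x,y\in Y$ points
with $h(f(x))=f(y)$. Let $\T$ be a separated family, possibly empty, of
$A$-markers that vanish at $x$ and $y$. Then for any $(\pi,\varepsilon)$ as
above, $h$ has a lift $h'$ with $h'(x)=y$ which respects every member of $\T$
via $(\pi,\varepsilon)$.
\end{lm}

\begin{proof}
Extend $\pi$ to a permutation of $A$, and extend $\varepsilon$ to $A$. The
formula $\rho(\tau)(\pi(g))=\varepsilon(g)\tau(g)$ defines a permutation $\rho$
of $\{-1,0,1\}^A$ that fixes $0$.

Let $R$ be the complement of the union of the supports. Then $R$ and the sets
$t^{-1}(\tau)$, for $t\in\T$ and $\tau\ne0$, partition $Y$ into full clopen
sets. Identify each of them with $X\times\Can$ over $X$. Let $h'$ map
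$t^{-1}(\tau)$ onto $t^{-1}(\rho(\tau))$ by $h\times\mathrm{id}$. On $R$ let
$h'=h\times k$, where the homeomorphism $k$ of $\Can$ takes the second
coordinate of $x$ to that of $y$. Then $h'(x)=y$, and $t\circ h'=\rho\circ t$
for all $t\in\T$.
\end{proof}

The second lemma says which homeomorphisms survive a marked level.

\begin{lm}\label{lm:limitlift}
In the situation of Definition \ref{defi:marked}, let $\pi$ be a permutation of
$A=\bigcup_nA_n$, let $\varepsilon:A\to\{\pm1\}$, and let $h$ be a homeomorphism
of $K_{<\gamma}$. Suppose that for each $g\in A$ we have
$t_n^{\pi(g)}\circ h=\varepsilon(g)t_n^g$ for all large $n$. Then $h$ has a lift
$\hat h$ to $K_\gamma$ with the following description: $\hat h(w,a)$ is the
unique point $(h(w),\bar a)\in K_\gamma$ such that, for each $g\in A$,
$$\bar a^{\pi(g)}_n=\varepsilon(g)\,a^g_n\qquad\text{for all large }n.$$
\end{lm}

\begin{proof}
By \eqref{eq:rule}, the point $w$ and a term $a^g_n$ determine all earlier terms
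$a^g_j$, and do so continuously. This gives uniqueness.

For each $g$ fix $n_g$ such that $g,\pi(g)\in A_{n_g}$ and the hypothesis on $g$
holds for $n\ge n_g$. Put $\bar a^{\pi(g)}_n=\varepsilon(g)a^g_n$ for
$n\ge n_g$. These terms satisfy \eqref{eq:rule} at $h(w)$, and we define the
earlier terms by \eqref{eq:rule}. The resulting map $\hat h$ is continuous. The
same construction for $h^{-1}$ and $\pi^{-1}$, with the corresponding signs,
gives its inverse.
\end{proof}

\section{The iteration and its flat conditions}\label{sec:iteration}

We work over a ground model of {\sf GCH}. Every level of a tower is tacitly
replaced, according to a fixed rule, by a homeomorphic closed subset of $\Can$.
So there are only $\aleph_1$ towers of countable length.

Let $Q_0$ be the set of towers of countable successor length, ordered by
end-extension. It adds a tower $(K_\alpha)_{\alpha<\omega_1}$. We write $K$ for
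the limit of this tower, computed in whichever extension is under discussion.

For $x,y\in K$, a condition in $Q(x,y)$ consists of an ordinal $\alpha<\omega_1$
and a homeomorphism $h$ of $K_\alpha$ with $h(x\res\alpha)=y\res\alpha$. A
condition is stronger than $h$ if it lifts $h$. The weakest condition is the
identity of $K_0$. By Lemma \ref{lm:lift}, every condition lifts to every higher
level. Hence a generic filter induces a homeomorphism of $K$ that takes $x$ to
$y$, and it continues to do so in all further extensions.

Let $(P_\xi)_{1\le\xi\le\omega_2}$ be the countable support iteration which
starts with $Q_0$ and at stage $i>0$ uses $Q(\dot x_i,\dot y_i)$. Here
$\dot x_i$ and $\dot y_i$ are $P_i$-names for points of $K$, to be chosen in
Lemma \ref{lm:hom}. Every condition has $0$ in its domain. Put
$P=P_{\omega_2}$. The induction in Lemma \ref{lm:dense} shows that no $P_i$ adds
reals, so the levels never acquire new points.

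\begin{defi}
A coordinate $i\in\dom p\setminus\{0\}$ is \emph{settled at $\alpha$} in $p$ if
$\alpha$ is at most the height of $p(0)$, if $p(i)$ is the canonical name of a
ground model homeomorphism of $K_\alpha$, and if $p\res i$ decides
$\dot x_i\res\alpha$ and $\dot y_i\res\alpha$. We then identify $p(i)$ with that
homeomorphism. The condition $p$ is \emph{flat of height $\delta$} if $p(0)$ has
height $\delta$ and all other coordinates are settled at $\delta$.
\end{defi}

\begin{lm}\label{lm:limit}
Let $p_0\ge p_1\ge\cdots$ be conditions in $P_\xi$. Suppose that the heights of
the towers $p_n(0)$ are not eventually constant, and let $\delta$ be their
supremum. Suppose also that for every nonzero $i\in\bigcup_n\dom p_n$, the
ordinals at which $i$ is settled in some $p_n$ are cofinal in $\delta$. Then
$(p_n)$ has a flat lower bound $p$ of height $\delta$. It can be chosen so that
each $p\res\eta$ depends only on the sequence $(p_n\res\eta)$.
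\end{lm}

\begin{proof}
Let $\dom p=\bigcup_n\dom p_n$, and let $p(0)$ be the union of the $p_n(0)$,
continued by the trivial level. For $i\ne0$, the settled values of $p_n(i)$ lift
one another. So they induce a homeomorphism $p(i)$ of $K_\delta=K_{<\delta}$.

Suppose inductively that $p\res i$ is a condition below all $p_n\res i$. It
decides $\dot x_i\res\alpha$ and $\dot y_i\res\alpha$ for cofinally many
$\alpha<\delta$. Since $K_\delta$ is trivial, it decides them for $\alpha=\delta$
as well. It therefore forces that $p(i)$ is a condition in
$Q(\dot x_i,\dot y_i)$ below every $p_n(i)$.
\end{proof}

\begin{lm}\label{lm:dense}
For $1\le\xi\le\omega_2$, every condition in $P_\xi$ has flat extensions of
arbitrarily large countable height. Moreover, $P_\xi$ adds no new
$\omega$-sequences of ground model elements.
\end{lm}

\begin{proof}
The second claim follows from the first by Lemma \ref{lm:limit}. We prove the
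first by induction on $\xi$. It is clear for $\xi=1$, and it follows from the
induction hypothesis if $\xi$ has uncountable cofinality.

Let $\xi=i+1$, and let $p$ and $\alpha<\omega_1$ be given. We may assume
$i\in\dom p$. By the induction hypothesis there are $\beta>\alpha$, a ground
model homeomorphism $h$ of $K_\beta$, and a flat $r\le p\res i$ of height above
$\beta$, such that $r$ forces $h\le p(i)$ and decides $\dot x_i\res\beta$ and
$\dot y_i\res\beta$. Pass to $r\cup\{(i,\check h)\}$. Repeat this $\omega$
times, always with $\alpha$ the last height reached, and apply Lemma
\ref{lm:limit}.

If $\xi$ is the supremum of $\xi_0<\xi_1<\cdots$, choose a decreasing sequence
$(p_n)$ below $p$ in which $p_n\res\xi_n$ is flat and the heights increase
strictly. Lemma \ref{lm:limit} applies again.
\end{proof}

\begin{lm}\label{lm:hom}
The forcing $P$ preserves cardinals and {\sf GCH}. The names $\dot x_i,\dot y_i$
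can be chosen so that $P$ forces $K$ to be homogeneous.
\end{lm}

\begin{proof}
By {\sf CH} there are at most $\aleph_1$ flat conditions with a given domain. If
two flat conditions agree on the intersection of their domains, their union is a
common extension. So the $\Delta$-system lemma shows that $P$ has the
$\aleph_2$-chain condition. It has a dense subset of size $\aleph_2$, and for
$\xi<\omega_2$ the forcing $P_\xi$ has one of size $\aleph_1$. Together with
Lemma \ref{lm:dense} this gives the first claim.

A point of $K$ is an $\omega_1$-sequence of ground model reals. By the chain
condition, any two points of $K$ in the final model lie in an intermediate
extension. Each $P_\xi$ with $\xi<\omega_2$ has at most $\aleph_2$ nice names for
pairs of points. The usual bookkeeping therefore makes every pair of points of
the final model occur as some $(x_i,y_i)$.
\end{proof}

\section{Statement of the main results}\label{sec:main}

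\begin{thm}\label{thm:main}
Assume {\sf GCH}. There is a forcing which adds no reals, preserves cardinals
and {\sf GCH}, and forces that there is an infinite, separable,
zero-dimensional, homogeneous compactum of weight $\aleph_1$ without nontrivial
convergent sequences.
\end{thm}

The second theorem shows that the hypothesis used in \cite{SF} could not have
replaced the forcing.

\begin{thm}\label{thm:diamond}
Assume $\dia^+$, or just that $\dia(S)$ holds for every stationary
$S\subseteq\omega_1$. Then every point of an infinite homogeneous compactum of
weight at most $\aleph_1$ is the limit of a nontrivial sequence.
\end{thm}

A separable compactum has weight at most $2^{\aleph_0}$. So Theorem
\ref{thm:diamond}, applied in $L$, and Theorem \ref{thm:main} combine as follows.

\begin{cor}
If {\sf ZFC} is consistent, then the statement ``every infinite separable
homogeneous compactum contains a nontrivial convergent sequence'' is independent
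of {\sf ZFC}+{\sf GCH}.
\end{cor}

Theorem \ref{thm:diamond} needs none of the machinery above, and we prove it
first.

\begin{proof}[Proof of Theorem \ref{thm:diamond}]
Let $X\subseteq[0,1]^{\omega_1}$ be an infinite homogeneous compactum. Let
$\pi_\alpha:X\to X_\alpha$ be the projection onto its image in $[0,1]^\alpha$,
and put $[u]=\pi_\alpha^{-1}(u)$ for $u\in X_\alpha$. Each $[u]$ is a
$G_\delta$-set, and every $G_\delta$-set containing $y$ contains some
$[y\res\alpha]$. The cozero sets of $X$ are the preimages of open subsets of the
$X_\alpha$, so by {\sf CH} there are at most $\aleph_1$ of them. Twice we shall
build a point of $X$ by prolonging initial segments. At limit steps we take
unions, which is legitimate by compactness.

\smallskip\noindent\emph{Step 1. If $W$ is a cozero set and $y\in\overline W$,
then $[y\res\alpha]\subseteq\overline W$ for some $\alpha$.}

This property of $y$, quantified over all $W$, is invariant under
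homeomorphisms. So it suffices to construct one point that has it. Treat the
cozero sets $W$ one at a time. If the current segment $u$ has
$[u]\not\subseteq\overline W$, prolong it to $u'$ with
$[u']\cap\overline W=\emptyset$. Otherwise prolong it arbitrarily. The resulting
point is as required.

\smallskip
Now fix $x\in X$. Let $S$ be the set of $\alpha$ for which $x$ has a closed
neighbourhood $U_\alpha$ such that $F_\alpha=\pi_\alpha(U_\alpha)$ is not a
neighbourhood of $x\res\alpha$.

\smallskip\noindent\emph{Step 2. The set $S$ is not stationary.}

Suppose it is. Each coordinate function of a homeomorphism $h$ of $X$, or of its
inverse, factors through some $X_\beta$ and so has a hereditarily countable
code. In particular, $h$ induces a homeomorphism of $X_\alpha$ for club many
$\alpha$. Applying $\dia(S)$ to the codes, we get homeomorphisms $h_\alpha$ of
$X_\alpha$, for $\alpha\in S$, such that every $h$ induces $h_\alpha$ for
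stationarily many $\alpha\in S$.

We build a point $y$ through initial segments whose lengths form a club $C$.
Suppose the current segment $u$ has length $\alpha\in S$ and
$h_\alpha(x\res\alpha)=u$. Put
$$W_\alpha=\pi_\alpha^{-1}\bigl(X_\alpha\setminus h_\alpha(F_\alpha)\bigr).$$
Then $u$ lies in the closure of $\pi_\alpha(W_\alpha)$. As $\pi_\alpha$ is a
closed map, $[u]$ meets $\overline{W_\alpha}$. By Step 1 we can prolong $u$ to
$u'$ with $[u']\subseteq\overline{W_\alpha}$. In all other cases we prolong $u$
arbitrarily.

Take a homeomorphism $h$ with $h(x)=y$, and take $\alpha\in S\cap C$ such that
$h$ induces $h_\alpha$. Then $y\in\overline{W_\alpha}$ by construction. But
$h(U_\alpha)$ is a neighbourhood of $y$ disjoint from $W_\alpha$, a
contradiction.

\smallskip\noindent\emph{Step 3. Construction of a sequence.}

The space $X$ has no isolated points. By a closure argument on basic open sets,
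the same is true of $X_\alpha$ for club many $\alpha$. Choose a club $D$ of such
ordinals disjoint from $S$. For $\alpha=\min D$ choose a nontrivial sequence in
$X_\alpha$ converging to $x\res\alpha$. We lift it along $D$.

Let $\alpha<\alpha'$ be consecutive in $D$. Since $\alpha\notin S$, every
neighbourhood of $x\res\alpha'$ projects onto a neighbourhood of $x\res\alpha$.
Fix a metric on $X_{\alpha'}$ and lift each term to a point of its fibre nearest
to $x\res\alpha'$. The lifted sequence converges to $x\res\alpha'$. At limit
points of $D$ and at $\omega_1$, convergence is preserved because it is
coordinatewise. We end with a nontrivial sequence converging to $x$.
\end{proof}

\section{Final preparations}\label{sec:final}

A homeomorphism lifts to a marked level if it permutes the coordinates of the
markers up to signs. We shall fix the permutations in advance, as translations
in a free group. The signs must be left open, so we keep one condition for each
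possible choice of them.

Consider the free group whose \emph{letters} are the ordinals $i$ with
$0<i<\omega_2$. Let $e$ be its identity.

\begin{defi}
\begin{enumerate}[a)]
\item A \emph{frame} is a pair $(J,A)$, where $J$ is a finite set of letters and
$A$ is a finite subset of the subgroup $\langle J\rangle$ with $e\in A$. Its set
of \emph{edges} is $E=\{(i,g)\in J\times A\mid ig\in A\}$.
\item A \emph{pattern} is a function $s:E\to\{\pm1\}$. For distinct patterns,
$\Delta(s,s')$ is the least letter $i$ such that $s(i,g)\ne s'(i,g)$ for some
$g$. We put $\Delta(s,s)=\omega_2$.
\item For $i\in J$, a homeomorphism $h$ \emph{respects} an $A$-marker $t$
\emph{via} $(i,s)$ if $t^{ig}\circ h=s(i,g)\,t^g$ whenever $(i,g)\in E$.
\item A \emph{system} over the frame is a family $(p_s)$ of conditions in $P$,
indexed by the patterns, such that
$$p_s\res\Delta(s,s')=p_{s'}\res\Delta(s,s')\qquad\text{for all }s,s'.$$
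It is \emph{flat of height $\delta$} if every $p_s$ is.
\end{enumerate}
\end{defi}

If we join $g$ to $ig$ for each edge $(i,g)$, we get a subgraph of the Cayley
graph of a free group. It has no cycles.

All members of a system have the same tower. Systems are ordered termwise. Given
a system, a pattern $s$ and a condition $q\le p_s$, we can \emph{update} the
system by putting
$$p'_{s'}=q\res\Delta(s,s')\ \cup\ p_{s'}\res[\Delta(s,s'),\omega_2).$$
Each $p'_{s'}$ is a condition below $p_{s'}$, and $p'_s=q$. The new family is a
system. Indeed, let $\eta=\Delta(s',s'')$. Either both $\Delta(s,s')$ and
$\Delta(s,s'')$ are at least $\eta$, or these two ordinals are equal. In both
cases $p'_{s'}\res\eta=p'_{s''}\res\eta$.

\begin{lm}\label{lm:flatten}
Below every system over $(J,A)$ there are flat systems of arbitrarily large
height all of whose members have $J$ in their domains.
\end{lm}

\begin{proof}
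Add the missing letters of $J$ to the domains, with the weakest condition as
value. Then run through the patterns cyclically for $\omega$ steps. At each
step, update with a flat extension of the current member whose height exceeds
all previous heights and the given bound. Apply Lemma \ref{lm:limit} to each
pattern. By its last sentence, the lower bounds form a system.
\end{proof}

The next lemma is the counterpart of choosing, in \cite{SF}, a level suitable
for all the maps in play. There is a circularity to overcome. The marker must
vanish at the points $x_i$ and $y_i$, and it must be respected by the
homeomorphisms. But the points depend on the homeomorphisms added at earlier
coordinates. We resolve this by working with many candidate markers at once.

\begin{lm}[Marking Lemma]\label{lm:marking}
Let $(p_s)$ be a flat system of height $\delta$ over $(J,A)$, with
$J\subseteq\dom p_s$ for all $s$. Suppose that every $p_s$ forces that
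$\dot z_m\to\dot z$ in $K$ and that the points $\dot z_m\res\delta$ are pairwise
distinct. Let $s^*$ be a pattern, let $\sigma\in\{\pm1\}$, and let
$O\subseteq K_\delta$ be open with $p_{s^*}\Vdash\dot z\res\delta\in O$.

Then there are a flat system $(q_s)$ below $(p_s)$ of height above $\delta$, an
$A$-marker $t$ for $K_{\delta+1}\to K_\delta$, and $m<\omega$ such that
\begin{enumerate}[a)]
\item for all $s$ and $i\in J$, the homeomorphism $q_s(i)$ respects $t$ via
$(i,s)$, and $q_s\res i\Vdash t(\dot x_i)=t(\dot y_i)=0$;
\item $q_s\Vdash t(\dot z)=0$ for all $s$;
\item $q_{s^*}$ forces that $\dot z_m\res\delta\in O$ and
$t^e(\dot z_m)=\sigma$.
\end{enumerate}
\end{lm}

\begin{proof}
Add the level $K_{\delta+1}=K_\delta\times\Can$ to the common tower. Put
$c=2|J|+1$, and choose a separated family $\T$ of $|A|+c\,2^{|E|}+1$ many
$A$-markers. During the proof $(p_s)$ denotes the current system and $\T$ the
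current family.

We treat the patterns one at a time. Once $s$ has been treated, there will be
homeomorphisms $h^s_i$ of $K_{\delta+1}$, for $i\in J$, such that the following
holds for all $i\in J$ and $t\in\T$.
\begin{enumerate}
\item[$(*)_s$] The map $h_i^s$ respects $t$ via $(i,s)$. The condition
$p_s\res i$ forces that $p_s(i)$ lifts $h^s_i$ and that
$t(\dot x_i)=t(\dot y_i)=0$. The condition $p_s$ forces $t(\dot z)=0$.
\end{enumerate}
This remains true when the system is strengthened or $\T$ is shrunk.

\smallskip\noindent\emph{Treating a pattern $s$.}
Let $\eta$ be the largest value of $\Delta(s,s')$ for a pattern $s'$ treated
earlier, or $\eta=1$ if there is none. If $i\in J$ and $i<\eta$, then $s$ agrees
with such an $s'$ on all edges with letter at most $i$, and
$p_s\res(i+1)=p_{s'}\res(i+1)$. So $h_i^s=h_i^{s'}$ meets the requirements on
$i$.

The earlier updates have not changed $p_s$ at coordinates $i\ge\eta$. Go through
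the letters $i\in J$ with $i\ge\eta$ in increasing order, doing the following.
\begin{itemize}
\item Strengthen the part of the condition below $i$ so that it decides
$\dot x_i\res(\delta+1)$ and $\dot y_i\res(\delta+1)$.
\item Remove from $\T$ the markers that fail to vanish at these two points. At
most two are removed, since the supports are disjoint.
\item Coordinate $i$ is still a homeomorphism of $K_\delta$. Replace it by a
lift $h_i^s$ as in Lemma \ref{lm:lift}, which takes the first point to the second
and respects all of $\T$ via $(i,s)$.
\end{itemize}
Finally, strengthen the whole condition so that it decides
$\dot z\res(\delta+1)$ and all $\dot z_m\res(\delta+1)$. This is possible by
Lemma \ref{lm:dense}. Remove the marker, if any, that fails to vanish at the
value of $\dot z\res(\delta+1)$, and update the system. Now $(*)_s$ holds, and at
most $c$ markers have been removed.

\smallskip\noindent\emph{Attaching the sequence.}
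We treat $s^*$ first, and modify $\T$ before going on. Let $u$ and $u_m$ be the
decided values of $\dot z\res(\delta+1)$ and $\dot z_m\res(\delta+1)$. The $u_m$
are pairwise distinct and converge to $u$. Let $Z$ be the finite set consisting
of $u$ and the decided values of $\dot x_i\res(\delta+1)$ and
$\dot y_i\res(\delta+1)$ for $i\in J$.

Let $g\mapsto\varphi_g$ be the action of $\langle J\rangle$ on $K_{\delta+1}$
with $\varphi_i=h_i^{s^*}$. Since the graph of the frame has no cycles, there are
signs $\varepsilon_g$, for $g\in A$, with
$$\varepsilon_e=\sigma,\qquad
\varepsilon_{ig}=s^*(i,g)\,\varepsilon_g\quad\text{for }(i,g)\in E.$$
Remove from $\T$ the at most $|A|$ markers that fail to vanish at one of the
points $\varphi_g(u)$, $g\in A$. Let $R$ be the complement of the union of the
remaining supports. It is a full clopen set containing these points.

Put $F_m=\{\varphi_g(u_m)\mid g\in A\}$. For all large $m$ we have
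$F_m\subseteq R$ and $u_m\res\delta\in O$. Each point belongs to at most $|A|$ of
the sets $F_m$. So we can choose such large numbers $m(t)$, for $t\in\T$, with
the sets $F_{m(t)}$ pairwise disjoint and disjoint from $Z$.

By Lemma \ref{lm:bundles}.b) we have $R\cong K_\delta\times\Can$ over
$K_\delta$. Hence there is a closed set $\Sigma\subseteq R$ which projects onto
$K_\delta$ and misses all the finite sets $F_{m(t)}$. Choose clopen
neighbourhoods $W_t$ of $u_{m(t)}$ so small that the sets
$\bigcup_{g\in A}\varphi_g(W_t)$, for $t\in\T$, are pairwise disjoint subsets of
$R\setminus(Z\cup\Sigma)$. Define
$$\tilde t^{\,g}=t^g+\varepsilon_g\,\mathbf 1_{\varphi_g(W_t)}\qquad(g\in A).$$

As $t$ vanishes on $R$, the map $\tilde t$ has values in $\{-1,0,1\}^A$ and
agrees with $t$ on the support of $t$. So the preimage of each nonzero value is
full. The new supports are pairwise disjoint and miss $\Sigma$. Thus the maps
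$\tilde t$ form a separated family of markers, and they vanish on $Z$.

For $(i,g)\in E$ we have $\varphi_{ig}=\varphi_i\circ\varphi_g$, and therefore
$$\bigl(\varepsilon_{ig}\mathbf 1_{\varphi_{ig}(W_t)}\bigr)\circ\varphi_i
=s^*(i,g)\,\varepsilon_g\mathbf 1_{\varphi_g(W_t)}.$$
Hence $h_i^{s^*}$ respects $\tilde t$ via $(i,s^*)$. We replace $\T$ by
$\{\tilde t\mid t\in\T\}$. Then $(*)_{s^*}$ still holds, and in addition
$\tilde t^{\,e}(u_{m(t)})=\sigma$ for each of the new markers.

\smallskip\noindent\emph{Conclusion.}
Treat the remaining patterns. Altogether at most $|A|+c\,2^{|E|}$ markers are
removed, so some $\tilde t$ survives. This marker, the number $m(t)$, and a flat
system below the current one given by Lemma \ref{lm:flatten} are as required.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We use the forcing $P$ of Section \ref{sec:iteration}. By Lemmas
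\ref{lm:separable}, \ref{lm:dense} and \ref{lm:hom}, it remains to show that $K$
has no nontrivial convergent sequence in the extension. Then $K$ is not
metrizable, and its weight is exactly $\aleph_1$.

Suppose that $p\in P$ forces that $(\dot z_m)$ is a nontrivial sequence in $K$
converging to $\dot z$. Since $\omega_1$ is preserved, we may assume that $p$ is
flat of height $\delta_0$ and forces the points $\dot z_m\res\delta_0$ to be
pairwise distinct. We reach a contradiction in four steps.
\begin{enumerate}
\item We apply the Marking Lemma $\omega$ times, over growing frames.
\item We add the marked level defined by the resulting markers. For every choice
of signs, the homeomorphisms in play lift to it.
\item We define a condition $q$ which chooses the signs coordinate by
coordinate, after the points $x_i$ and $y_i$ have been determined at the new
level.
\item We check that $q$ forces the sequence to diverge.
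\end{enumerate}

\subsection{The sequence of systems}
By recursion on $n$ we define increasing frames $(J_n,A_n)$ with edge sets $E_n$,
and flat systems $(p^n_s)$ over them of strictly increasing heights $\delta_n$,
with $J_n\subseteq\dom p^n_s$. We also define patterns $s_n$, signs $\sigma_n$,
$A_n$-markers $t_n$ for $K_{\delta_n+1}\to K_{\delta_n}$, and numbers $m_n$. For
every pattern $s$ of frame $n+1$ we shall have the following.
\begin{enumerate}[(A)]
\item $p^{n+1}_s\le p^n_{s\res E_n}$.
\item For $i\in J_n$, the map $p_s^{n+1}(i)$ respects $t_n$ via
$(i,s\res E_n)$, and $p^{n+1}_s\res i\Vdash t_n(\dot x_i)=t_n(\dot y_i)=0$.
\item $p^{n+1}_s\Vdash t_n(\dot z)=0$.
\item If $s\res E_n=s_n$, then $p^{n+1}_s$ forces that $t^e_j(\dot z_{m_n})=0$
for all $j<n$ and that $t^e_n(\dot z_{m_n})=\sigma_n$.
\end{enumerate}

Start with the frame $(\emptyset,\{e\})$ and the system whose only member is
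$p$. The steps are grouped into finite rounds. Within a round the frame is
fixed, and $(s_n,\sigma_n)$ runs through all pairs of a pattern and a sign.

At step $n$, apply Lemma \ref{lm:marking} to $(p^n_s)$, $s_n$, $\sigma_n$ and
$$O=\{w\in K_{\delta_n}\mid t_j(w)=0\text{ for all }j<n\}.$$
Its hypothesis on $O$ holds by (A) and (C) for the earlier steps. We obtain
$t_n$, $m_n$ and a flat system $(q_s)$. If the round continues, this is the next
system. If the round is over, enlarge the frame and assign to each new pattern
$s$ the condition $q_{s\res E_n}$. This is a system, because
$\Delta(s\res E_n,s'\res E_n)\ge\Delta(s,s')$. Lemma \ref{lm:flatten} gives
$(p^{n+1}_s)$ below it. In either case (A)--(D) hold.

Each step involves only countably many new letters. So by bookkeeping we can
enlarge the frames in such a way that $J=\bigcup_nJ_n$ contains every nonzero
element of every $\dom p^n_s$, and $A=\bigcup_nA_n$ equals $\langle J\rangle$.
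Then $\bigcup_nE_n=J\times A$.

\subsection{The new level}
Put $\gamma=\sup_n\delta_n$. The common towers of the systems have as their
union a tower $(K_\alpha)_{\alpha<\gamma}$. Let $q(0)$ be this tower continued by
the marked level $K_\gamma$ defined from the $t_n$. By Lemma \ref{lm:marked},
$q(0)\in Q_0$.

For a function $b:J\times A\to\{\pm1\}$ put $p^n_b=p^n_{b\res E_n}$. This is a
decreasing sequence of conditions below $p$. By the definition of a system,
\begin{equation}\label{eq:dep}
p^n_b\res\xi\ \text{ depends only on }\ b\res\bigl((J\cap\xi)\times A\bigr).
\end{equation}

Let $i\in J$. The homeomorphisms $p^n_b(i)$, defined for all large $n$, lift one
another. So they induce a homeomorphism $h_i^b$ of $K_{<\gamma}$. By (B),
$$t_n^{ig}\circ h^b_i=b(i,g)\,t_n^g\qquad\text{whenever }(i,g)\in E_n.$$
Apply Lemma \ref{lm:limitlift} with the permutation $g\mapsto ig$ of $A$ and the
signs $b(i,g)$. It gives a lift $\hat h^b_i$ of $h_i^b$ to $K_\gamma$. By
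\eqref{eq:dep}, this lift depends only on the values of $b$ at letters up to and
including $i$.

\subsection{Choosing the signs}
We define a condition $q$ with domain $\{0\}\cup J$, together with $P_i$-names
for the functions $b(i,\cdot):A\to\{\pm1\}$, by recursion on $i\in J$. We
maintain for $1\le\xi\le\omega_2$:
\begin{enumerate}
\item[$(\dagger)_\xi$] $q\res\xi$ forces that $p^n_{\dot b}\res\xi$ belongs to
the generic filter for every $n$.
\end{enumerate}
By \eqref{eq:dep} this statement refers only to the part of $\dot b$ already
defined. That part is forced to lie in the ground model, by Lemma
\ref{lm:dense}.

Clearly $(\dagger)_1$ holds. At a limit $\xi$, the statement follows from its
earlier instances by \eqref{eq:dep} and the fact recalled in Section
\ref{sec:prelim}. If $i\notin J$, then $i$ lies in none of the domains, and
$(\dagger)_{i+1}$ follows from $(\dagger)_i$.

Let $i\in J$, and work in an extension by a $P_i$-generic filter containing
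$q\res i$. Write
$$x_i\res\gamma=(v,a),\qquad y_i\res\gamma=(w,\bar a).$$
By $(\dagger)_i$ and (B), we have $t_n(v)=t_n(w)=0$ for all large $n$. By
\eqref{eq:rule}, the sequences $(a^g_n)_n$ and $(\bar a^g_n)_n$ are therefore
eventually constant, for every $g\in A$. Define
$$b(i,g)=\text{the eventual value of }a^g_n\cdot\bar a^{\,ig}_n.$$

This choice does not affect $p^n_b\res i$, which lies in the generic filter.
Hence $p^n_b(i)$, whenever it is defined, is a condition in $Q(x_i,y_i)$. It
follows that $h^b_i(v)=w$. By the choice of the signs and the description in
Lemma \ref{lm:limitlift},
$$\hat h^b_i(v,a)=(w,\bar a).$$
So $\hat h^b_i$ is a condition in $Q(x_i,y_i)$, and it lifts every $p^n_b(i)$.
Let $q(i)$ be a name for it. Then $(\dagger)_{i+1}$ holds.

\subsection{Divergence}
Take a $P$-generic filter containing $q$, and let $b$ be the resulting function.
By $(\dagger)_{\omega_2}$ the filter contains every $p_b^n$, and in particular
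$p$. Let $\chi:K\to\{\pm1\}$ be the continuous function with $\chi(x)=a^e_0$,
where $x\res\gamma=(w,a)$.

Fix a sign $\sigma$. Every round contains a step $n$ with $s_n=b\res E_n$ and
$\sigma_n=\sigma$. For such an $n$, (D) says that the first nonzero term of
$(t^e_j(z_{m_n}))_j$ occurs at $j=n$ and equals $\sigma$. So different such $n$
give different numbers $m_n$, and $\chi(z_{m_n})=\sigma$ by \eqref{eq:rule}.

Thus $\chi$ takes each of its two values at infinitely many of the points $z_m$.
This contradicts the convergence of $(z_m)$ and proves Theorem
\ref{thm:main}.\hfill$\square$

\section{Features, remarks and open problems}\label{sec:features}

\subsection{Features of the space}
An Efimov space is an infinite compactum that contains neither a nontrivial
convergent sequence nor a copy of $\beta\omega$. Our space is not of this kind.

\begin{prp}
In the model of Theorem \ref{thm:main}, the space $K$ maps continuously onto
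$2^{\omega_1}$ and contains a copy of $\beta\omega$.
\end{prp}

\begin{proof}
For each $\alpha$ partition $K_{\alpha+1}$ into two clopen sets that are full
over $K_\alpha$. These partitions are independent, by induction on the largest
index involved. So they define a continuous surjection $f:K\to2^{\omega_1}$. By
{\sf CH} there is an embedding $j:\beta\omega\to2^{\omega_1}$. Choose
$k(n)\in f^{-1}(j(n))$ for $n<\omega$, and extend $k$ continuously to
$\beta\omega$. Then $f\circ k=j$, so $k$ is an embedding.
\end{proof}

\subsection{On the hypothesis}
Theorem \ref{thm:diamond} needs diamond on more than one stationary set.

\begin{prp}
The conclusion of Theorem \ref{thm:diamond} does not follow from
{\sf GCH}+$\dia$.
\end{prp}

\begin{proof}
The flat conditions form a dense, countably closed subset of $P$. Indeed, Lemma
\ref{lm:limit} applies to a decreasing sequence of flat conditions whose heights
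do not stabilize. If the heights do stabilize, the union of a tail is a flat
lower bound. Countably closed forcing preserves $\dia$. So forcing with $P$ over
$L$ gives a model of {\sf GCH}+$\dia$ which contains the space of Theorem
\ref{thm:main}.
\end{proof}

\subsection{Larger weights and stronger properties}
By Theorem \ref{thm:diamond}, an example in $L$ would have weight at least
$\aleph_2$ and would be nonseparable. The proof of that theorem does not reach
such spaces, because it lifts sequences only between metrizable levels.

\begin{question}
Does {\sf ZFC} prove that there is an infinite homogeneous compactum without
nontrivial convergent sequences? Is there one in $L$?
\end{question}

One may also try to seal sequences of measures in place of sequences of points.

\begin{question}
Is it consistent that there is an infinite homogeneous compactum $K$ for which
$C(K)$ has the Grothendieck property?
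\end{question}

\end{document}
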